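# Motivic superpolynomials are polynomial topological invariants, and random p-adic matrices factor universally

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Cherednik's motivic superpolynomial of a plane curve singularity is a polynomial in $q$ that depends only on the equisingularity class. This holds for any number of branches, any row colours and any characteristic. We also prove the Lapid–Shusterman conjecture on factorization probabilities of Haar random matrices over local fields. Both proofs integrate over marked generators of a module.

## 1. Introduction

Throughout, $F$ is a non-archimedean local field of any characteristic, with integers $O$, uniformizer $\pi$ and residue field of size $q$. The valuation $v$, with $v(\pi)=1$, is extended to $\bar F$.

### 1.1. Motivic superpolynomials

Let $R$ be the complete local ring of a reduced plane curve singularity over $\mathbb F_q$, with normalization $\prod_\alpha O_\alpha$, where $O_\alpha\cong\mathbb F_q[[z]]$. Fix colours $c_\alpha\ge1$ and put $\Omega=\bigoplus O_\alpha^{c_\alpha}$. An $R$-submodule $L\subset\Omega$ is *standard* if it generates $\Omega$ over the normalization. The motivic superpolynomial is
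$$\mathcal H^{mot}=\sum_{L\text{ standard}}t^{\dim\Omega/L}\prod_{i=\max c_\alpha}^{\operatorname{rk}L-1}(1+aq^i),$$
where $\operatorname{rk}L$ is the minimal number of generators of $L$.

Cherednik and Philipp [CP], and in this generality Cherednik [Ch], conjectured that $\mathcal H^{mot}$ is polynomial in $q$ and equals the DAHA superpolynomial of the link. In particular it should be a topological invariant. Both polynomiality and topological invariance are stated as open in [Ch, §1].

The best general result I know is due to Kivinen and Tsai [KTs]. It concerns the specialization $t=1$, without colours and with tame ramification. Results that keep $t$ concern special families:

- certain semigroups [CP], building on Piontkowski [Pi];
- the curves $y^n=x^d$ with $\gcd(n,d)=1$ or $n\mid d$ [KTr];
- torus-knot singularities in higher rank [HJO].

We work in a wider setting. Let $P_\alpha\in O[x]$ be finitely many distinct monic irreducible polynomials with $P_\alpha\equiv x^{n_\alpha}\pmod\pi$. Write $E_\alpha=F[x]/P_\alpha=F(\theta_\alpha)$, with integers $O_\alpha$. Define $\Omega$ and standard $O[x]$-submodules as above, and put $n=\sum c_\alpha n_\alpha$. The *numerical type* $\tau$ consists of the numbers $n_\alpha$, $c_\alpha$, $v(\operatorname{Res}(P_\alpha,P_{\alpha'}))$ and
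$$\beta_m(\theta_\alpha)=\sup\{v(g(\theta_\alpha)):g\in F[x]\text{ monic of degree }m\},\qquad 0\le m<n_\alpha .$$

**Theorem 1.** For each numerical type $\tau$, integer $j$ and partition $\kappa$ of $n$, there is a polynomial $N_{\tau,j,\kappa}$ with integer coefficients and the following property. For every $F$ and every family of type $\tau$ over $F$, exactly $N_{\tau,j,\kappa}(q)$ standard modules $L$ have $O$-colength $j$ and Jordan type $\kappa$ for $x$ acting on $L/\pi L$.

**Corollary 2.** $\mathcal H^{mot}$ is given by a polynomial in $\mathbb Z[q,t,a]$. This polynomial depends only on the semigroups of the branches, their pairwise intersection numbers and the colours.

The semigroups and intersection numbers form the equisingularity class, which for complex germs is equivalent to the topological type. So Corollary 2 settles polynomiality and topological invariance. I do not prove the equality with DAHA superpolynomials.

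Theorem 1 also shows that the same polynomials occur in mixed characteristic, as [Ch] observed in examples. Taking all $c_\alpha=1$ and summing over $j,\kappa$ gives the orbital integrals of $\mathfrak{gl}_n(O)$ at topologically nilpotent regular semisimple elements, wildly ramified ones included.

### 1.2. Random matrices

The *splitting type* $\sigma$ of a separable polynomial is the multiset of pairs $(e,f)$, ramification index and residue degree, of its irreducible factors. If $(e,f)$ occurs $m_{e,f}$ times, put $\gamma_\sigma=\prod f^{m_{e,f}}m_{e,f}!$. Let $\Lambda=\mathbb Z[q^{\pm1},\Phi_m(q)^{-1}:m\ge2]$, where the $\Phi_m$ are the cyclotomic polynomials.

**Theorem 3.** For each splitting type $\sigma$ of degree $n$ there is $R_\sigma\in\Lambda$, with $R_\sigma(1/q)=R_\sigma(q)$, such that for every $F$ the characteristic polynomial of a Haar random $A\in M_n(O)$ has type $\sigma$ with probability $R_\sigma(q)/\gamma_\sigma$.

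Consequently, the degrees of its irreducible factors form a given partition $\mathbf d$ with probability
$$\frac1{z_{\mathbf d}}\cdot\frac{N_{\mathbf d}(q)}{D_{\mathbf d}(q)} .$$
Here $z_{\mathbf d}$ is the order of the centralizer of a permutation of cycle type $\mathbf d$. The polynomials $N_{\mathbf d},D_{\mathbf d}\in\mathbb Z[q]$ are independent of $F$, monic, palindromic and of equal degree, and $D_{\mathbf d}$ is a product of cyclotomic polynomials other than $q-1$.

The second statement is Conjecture C.4 of Lapid and Shusterman [LS], who identify these probabilities with limiting Plancherel masses for $\mathrm{GL}_n(F)$. Known cases include $n=2$ [LS] and the totally split type [SV].

The analogue for random polynomials was conjectured in [BCFG]. Its tame case is treated in [GWY], and its wild case in a companion paper announced there. I have not seen that companion proof, and the one-generator case of §6 may overlap with it.

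### 1.3. Method

Our method has a parallel in Caruso [Ca], who counts the roots of $P$ that generate an étale algebra $E$ as surjections $F[x]/P\to E$. He integrates over the marked generator instead of the polynomial, and uses Euclidean division to linearize the computation.

We mark several generators of a module and work with their matrix of relations. Giving the generators rationally independent weights makes the off-diagonal coefficients of this matrix matter only one at a time. This produces an elementary recursion.

Descent by depth follows the spirit of Waldspurger's work and of [KTs]. MacLane's key polynomials [Ma] replace Puiseux expansions, so no tameness is needed. The inversion argument in §6.4 extends the generating-function identities of [BCFG].

## 2. Norms and valuations

Norms on $F$-vector spaces are written additively and take real values on nonzero vectors. Put $\operatorname{gr}V=\bigoplus_{\gamma\in\mathbb R}V_{\ge\gamma}/V_{>\gamma}$, and write $\operatorname{in}(y)$ for the initial form of $y$.

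We use the following standard facts in finite dimension [We, Ch. II]. Orthogonal bases exist, and they are exactly the families whose initial forms are a basis over $\operatorname{gr}F=\mathbb F_q[\pi^{\pm1}]$. The induced norm on $\det V$ gives the wedge of an orthogonal basis the sum of its values.

A *graded field* is a commutative graded ring whose nonzero homogeneous elements are invertible.

**Definition.** A *pair* $(\mu,\phi)$ consists of a real valuation $\mu$ on $F[x]$ extending $v$ and a monic polynomial $\phi$ of degree $m\ge1$, such that:

- the initial forms of the polynomials of degree $<m$ span a graded subfield $K$ of $G=\operatorname{gr}_\mu F[x]$;
- $T=\operatorname{in}(\phi)$ is transcendental over $K$.

Then $\phi$-adic expansions are orthogonal and $G=K[T]$. The degrees in $K$ form a group $\frac1e\mathbb Z$, and $K_0$ has $Q=q^f$ elements, with $ef=m$. We call $(e,f)$ the *invariants* and put
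$$\lambda=\mu(\phi),\qquad s=e\lambda .$$

Homogeneous elements of $K[T]$ satisfy Euclidean division, unique factorization and the Chinese remainder theorem. A *prime* is a monic homogeneous irreducible $\psi\in K[T]$, and $\deg\psi$ denotes its degree in $T$.

If $s$ is irrational, $T$ is the only prime. Suppose $s$ has denominator $b$, and choose $0\ne\eta\in K_{b\lambda}$. The monic homogeneous polynomials of degree $k$ are
$$T^{k-bl}\eta^lR(T^b/\eta),\qquad l=\lfloor k/b\rfloor,$$
with $R$ monic of degree $l$ over $K_0$. There are $Q^{\lfloor k/b\rfloor}$ of them. The primes $\psi\ne T$ correspond to the monic irreducible $R$ with $R(0)\ne0$. If $\deg R=d$, then $G/\psi$ is a graded field with invariants $(eb,fd)$.

**Lemma 2.1 (MacLane).** Let $\psi$ be a prime, and let $\phi'$ be monic of degree $m'=m\deg\psi$ with $\operatorname{in}(\phi')=\psi$. Put $\lambda_\psi=\mu(\phi')$ and
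$$\mu'_{\lambda'}\Big(\sum a_i\phi'^i\Big)=\min_i\big(\mu(a_i)+i\lambda'\big)\qquad(\deg a_i<m').$$
Then $\mu'_{\lambda_\psi}=\mu$. For $\lambda'>\lambda_\psi$, $(\mu'_{\lambda'},\phi')$ is a pair with graded field $G/\psi$.

*Proof.* The first claim is the uniqueness of $\psi$-adic expansions in $G$.

Take nonzero $g,h$ of degree $<m'$ and write $gh=a_0+a_1\phi'$. Since $\psi\nmid\operatorname{in}(g)\operatorname{in}(h)$, we have $\mu(a_0)=\mu(gh)\le\mu(a_1\phi')$ and $\operatorname{in}(a_0)\equiv\operatorname{in}(g)\operatorname{in}(h)\pmod\psi$. For $\lambda'>\lambda_\psi$, the term $a_1\phi'$ has strictly larger value than $a_0$. So $\mu'_{\lambda'}$ defines a ring filtration with graded ring $(G/\psi)[T']$. This ring is a domain, so $\mu'_{\lambda'}$ is a valuation. ∎

We call this family the *ray* of $\psi$, *born* at time $\lambda_\psi$. For $\psi=T$ we take $\phi'=\phi$, so the current ray continues. For $\psi\ne T$, the new ray is born at an integer value of its parameter $s$, namely $eb\cdot bd\lambda$. The *height* $\lambda/m$ does not jump when we pass to a new ray.

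The *initial ray* has $\phi=x$ and $\mu_\lambda(\sum a_ix^i)=\min(v(a_i)+i\lambda)$, for $\lambda\in\mathbb R$.

## 3. Counting norms by marked generators

Fix a pair $(\mu,\phi)$. In this section the $P_\alpha\in F[x]$ are any distinct monic irreducible polynomials. Put
$$E=\prod E_\alpha,\qquad V=\bigoplus E_\alpha^{c_\alpha}\supset\Omega=\bigoplus O_\alpha^{c_\alpha}.$$
Let $E_{\ge\gamma}$ be the set of elements whose components all have valuation at least $\gamma$.

A norm $\nu$ on $V$ is *$\mu$-bounded* if $\nu(gy)\ge\mu(g)+\nu(y)$ for all $g\in F[x]$ and $y\in V$. Then $\operatorname{gr}_\nu V$ is a graded $G$-module. If such a norm exists, applying the inequality to high powers of $g$ gives
$$v(g(\theta_\alpha))\ge\mu(g)\quad\text{for all }g.\tag{3.1}$$
When (3.1) holds, we say that $\theta_\alpha$ *lies above* $\mu$.

Call $\nu$ *standard* if $\sum_{y\ne0}E_{\ge-\nu(y)}\,y=\Omega$. Let $-D(\nu)$ be the norm of a generator of $\det_O\Omega$. For a graded $G$-module $M$ of finite dimension over $K$, put
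$$Z_V(M)=|\operatorname{Aut}M|\sum_\nu t^{D(\nu)},$$
summed over the standard $\mu$-bounded norms with $\operatorname{gr}_\nu V\cong M$.

This sum is finite. Indeed, there is $C$ such that $\pi^CE_{\ge\gamma}$ lies in the image of $\{g:\mu(g)\ge\gamma\}$ for all $\gamma$. Hence $\pi^C\Omega\subset V_{\ge0}\subset\Omega$, and $M$ prescribes the values of $\nu$.

### 3.1. Presentations

Fix sizes $k=(k_i)$ in $\mathbb Z_{\ge0}$ and real weights $w=(w_i)$. Write $|k|=\sum k_i$. Indices with $k_i=0$ are always deleted, and $r$ is the number that remain. Put
$$\mathcal P=\bigoplus F[x]\varepsilon_j\supset W=\bigoplus F[x]_{<k_jm}\,\varepsilon_j,$$
with the norm $\sum g_j\varepsilon_j\mapsto\min(\mu(g_j)+w_j)$.

Let $\mathcal X$ be the affine space of $r\times r$ matrices $X$ with rows $\rho_i\in\phi^{k_i}\varepsilon_i+W$. Volumes on $W$ and $\mathcal X$ are normalized by the monomial bases. Define
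$$\mathcal X^-=\{X:\rho_i-\phi^{k_i}\varepsilon_i\in W_{\ge k_i\lambda+w_i}\text{ for all }i\},$$
and define $\mathcal X^+$ in the same way with $>$.

A *cell* $\mathcal C\subset\mathcal X^-$ is obtained by fixing all the $\operatorname{in}(\rho_i)$. It is a translate of $\mathcal X^+$. Its *module* is $M_{\mathcal C}=\operatorname{gr}\mathcal P/(\operatorname{in}\rho_i)_i$.

The cell is *diagonal* if $\operatorname{in}(\rho_i)=g_i\varepsilon_i$ for all $i$. In that case only the diagonal term of the determinant has minimal value, so
$$\operatorname{in}(\det X)=\prod g_i.\tag{3.2}$$

A *frame* is a tuple $y\in V^r$ such that $h_y:W\to V$, $g\varepsilon_j\mapsto gy_j$, is bijective. A frame determines a unique $X(y)\in\mathcal X$ whose rows are relations among the $y_j$. Let $d(y)=v(\det h_y)$, computed in the monomial basis of $W$ and an $O$-basis of $\Omega$. Call $y$ *standard* if $\sum E_{\ge-w_j}y_j=\Omega$.

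For a nonempty compact open set $\mathcal S\subset\mathcal X$, put
$$I_V(\mathcal S)=\frac1{\operatorname{vol}\mathcal S}\int_{y\text{ standard},\ X(y)\in\mathcal S}t^{d(y)}q^{r\,d(y)}\,dy,\qquad\operatorname{vol}\Omega^r=1.$$
If $\mathcal S$ is a union of cells, then $I_V(\mathcal S)$ is the average of $I_V$ over those cells.

**Proposition 3.1.** For every cell $\mathcal C$,
$$I_V(\mathcal C)=\Xi(k)\,Z_V(M_{\mathcal C}),\qquad \Xi(k)=t^{\delta}\prod_j\frac{\operatorname{vol}W_{>w_j}}{\operatorname{vol}W_{>w_j+k_j\lambda}},$$
where $\delta$ is the norm of the wedge of the monomial basis of $W$.

*Proof.* Measure $\sum g_j\varepsilon_j$ by $\max_j(\deg g_j-k_jm)$. This quantity is negative exactly on $W$, and $\rho_i$ has leading term $x^{k_im}\varepsilon_i$. Euclidean division therefore gives
$$\mathcal P=W\oplus\bigoplus F[x]\rho_i,$$
and $\det X$ is the characteristic polynomial of $x$ on $\mathcal P/(\rho_i)_i\cong W$.

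For $X\in\mathcal C$, the same division over $K[T]$ gives $\operatorname{gr}\mathcal P=\operatorname{gr}W\oplus\bigoplus G\operatorname{in}(\rho_i)$. So the first decomposition is orthogonal. The quotient norm on $\mathcal P/(\rho_i)_i$ is thus the norm of $W$. It is $\mu$-bounded, with graded module $M_{\mathcal C}$. Consequently a frame with $X(y)\in\mathcal C$ yields a $\mu$-bounded norm $\nu$ on $V$ and an isomorphism $\iota:M_{\mathcal C}\to\operatorname{gr}_\nu V$.

Conversely, given $(\nu,\iota)$, choose any lifts $y_j$ of the $\iota(\varepsilon_j)$. The resulting map $\mathcal P\to V$ does not decrease norms, and it maps $\operatorname{gr}W$ bijectively onto $\operatorname{gr}V$. So $h_y$ is an isometry, and $X(y)\in\mathcal X^-$. The kernel of $\operatorname{gr}\mathcal P\to M_{\mathcal C}$ contains only one element of $T^{k_i}\varepsilon_i+\operatorname{gr}W$. Hence $X(y)\in\mathcal C$.

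The frames giving $(\nu,\iota)$ therefore form a translate of $\prod V_{>w_j}$. On this set $d(y)=\delta+D(\nu)$, and its volume is $q^{-rd(y)}\prod\operatorname{vol}W_{>w_j}$.

Every $y'\in V$ can be written as $\sum g_jy_j$ with $\mu(g_j)+w_j\ge\nu(y')$, and $\nu(y_j)=w_j$. By (3.1), the frame $y$ is standard exactly when $\nu$ is. Now sum over $(\nu,\iota)$ and divide by $\operatorname{vol}\mathcal C=\prod\operatorname{vol}W_{>w_j+k_j\lambda}$. ∎

### 3.2. Splitting

Suppose $\theta_\alpha$ lies above $\mu$. The kernel of $G\to\operatorname{gr}E_\alpha$ is generated by a prime $\psi$, which we call the *direction* of $\theta_\alpha$. Thus $v(g(\theta_\alpha))=\mu(g)$ exactly when $\psi\nmid\operatorname{in}(g)$.

On the ray of $\psi$, it follows that $\theta_\alpha$ lies above $\mu'_{\lambda'}$ for all $\lambda'\le v(\phi'(\theta_\alpha))$. This bound exceeds $\lambda_\psi$. The direction is $\operatorname{in}(\phi')$ before the bound is reached, and is a different prime at the bound.

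The valuation of $E_\alpha$ is a $\mu$-bounded norm, and $\operatorname{gr}E_\alpha$ is a sum of shifted copies of $G/\psi$. By the preceding proof and (3.2), $\operatorname{in}(P_\alpha)$ is a power of $\psi$ and $\mu(P_\alpha)=n_\alpha\lambda/m$, where $n_\alpha=\deg P_\alpha$. So two roots with different directions satisfy
$$v(\operatorname{Res}(P_\alpha,P_{\alpha'}))=n_\alpha n_{\alpha'}\lambda/m.\tag{3.3}$$

**Proposition 3.2.** Suppose all the $\theta_\alpha$ lie above $\mu$. Let $V=\bigoplus V_\psi$ be the decomposition by direction, and let $M=\bigoplus M_\psi$ be the primary decomposition. Then
$$Z_V(M)=\prod_\psi Z_{V_\psi}(M_\psi).$$

*Proof.* Choose $g$ with $\mu(g)\ge0$ whose class in $G_0$ is $1$ modulo $\psi$ and $0$ modulo the other directions. If $p$ is the residue characteristic, the operators $g^{p^i}$ converge to the projection onto $V_\psi$. So every $\mu$-bounded norm is the orthogonal sum of its restrictions to the $V_\psi$.

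Since $v(\phi'(\theta_\alpha))>\mu(\phi')$ for the roots with direction $\psi$, the element $\psi$ is nilpotent on $\operatorname{gr}V_\psi$. Thus the $\operatorname{gr}V_\psi$ are the primary components of $\operatorname{gr}V$. Standardness is checked on each summand, $D$ is additive, and $\operatorname{Aut}M=\prod\operatorname{Aut}M_\psi$. ∎

## 4. Moving along a ray

From now on $k\in\mathbb Z_{\ge0}^n$, and $w\in\mathbb R^n$ is *generic*, meaning that $1,w_1,\dots,w_n$ are linearly independent over $\mathbb Q$. On a ray with invariants $(e,f)$, put
$$\omega=ew,\qquad M(k)=\bigoplus(G/T^{k_i})\varepsilon_i .$$

Write $\rho_i-\phi^{k_i}\varepsilon_i=\sum_j\sum_{a<k_j}B_{ija}\phi^a\varepsilon_j$ with $\deg B_{ija}<m$. The set $\mathcal X^-$ is defined by
$$e\mu(B_{ija})\ge(k_i-a)s+\omega_i-\omega_j,\tag{4.1}$$
and $\mathcal X^+$ by the strict inequalities. The left side is integral and does not depend on $\lambda$.

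Call the slot $(i,j,a)$ *critical* when the right side is an integer. A critical slot has $Q$ possible leading coefficients. The critical times form a discrete set, and between them $\mathcal X^-=\mathcal X^+$ is constant. Let $\mathcal X(\lambda-0,k)$ and $\mathcal X(\lambda+0,k)$ denote this set just before and just after time $\lambda$.

**Lemma 4.1.** Both sets are unions of cells at time $\lambda$. Every cell of $\mathcal X(\lambda+0,k)$ has module $M(k)$. The module of a uniformly random cell of $\mathcal X(\lambda-0,k)$ is distributed as follows.

**(a)** Suppose $s$ is irrational, and there are $i\ne j$ and an integer $c\ge1$ with
$$cs+\omega_i-\omega_j\in\mathbb Z,\qquad 0\le k_i-c<k_j.$$
Then the module is $M(k)$ with probability $1/Q$, and $M(k')$ otherwise. Here $k_i'=k_j+c$, $k_j'=k_i-c$, and the other sizes are unchanged.

**(b)** For any other irrational $s$, the module is $M(k)$.

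**(c)** If $s$ is rational, the module is $\bigoplus(G/g_i)\varepsilon_i$. The $g_i$ are independent uniform monic homogeneous polynomials of degrees $k_i$.

*Proof.* For rational $s$, only diagonal slots can be critical, and their thresholds increase with $s$. So the two sets are $\mathcal X^-$ and $\mathcal X^+$, which gives (c).

Let $s$ be irrational. By genericity, at most one triple $(i,j,c)$ with $c\ge1$ satisfies $cs+\omega_i-\omega_j\in\mathbb Z$. The only possible critical slots are then $(i,j,k_i-c)$ and $(j,i,k_j+c)$. The first requires $k_i-c<k_j$ and the second requires $k_j+c<k_i$, so at most one of them exists.

*First slot.* Put $a=k_i-c$. The threshold increases, so the two sets are $\mathcal X^-$ and $\mathcal X^+$. The relations involving $\varepsilon_i$ and $\varepsilon_j$ are
$$T^{k_i}\varepsilon_i+\xi T^a\varepsilon_j=0,\qquad T^{k_j}\varepsilon_j=0,$$
where $\xi$ takes $Q$ values. For $\xi=0$ the module is $M(k)$. For $\xi\ne0$, put $\varepsilon_j'=\varepsilon_j+\xi^{-1}T^c\varepsilon_i$, which is homogeneous of degree $w_j$. The relations become $T^a\varepsilon_j'=0$ and $T^{k_j+c}\varepsilon_i=0$. This proves (a).

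*Second slot.* The threshold decreases, so the two sets are $\mathcal X^+$ and $\mathcal X^-$, in that order. The altered relation is $T^{k_j}(\varepsilon_j+\xi T^c\varepsilon_i)=0$. After a change of generator, the module is $M(k)$ for every $\xi$.

If no slot is critical, both sets equal $\mathcal X^+$. ∎

In case (c), factor $g_i=\prod_\psi\psi^{l_{\psi,i}}$. The $\psi$-primary component is $\bigoplus(G/\psi^{l_{\psi,i}})\varepsilon_i$, the module of a diagonal cell with sizes $(\deg\psi)l_\psi$. By Lemma 2.1, and because the value of $s$ at that time is rational,
$$\text{this cell is the set }\mathcal X(\lambda_\psi+0,l_\psi)\text{ on the ray of }\psi.\tag{4.2}$$

## 5. Proofs of Theorem 1 and Corollary 2

Put $\lambda_1=1/(2n)$, and fix a generic $w\in(0,\lambda_1)^n$.

**Step 1: the initial value.** Pad $\kappa$ with zeros, and let $\mathcal S=\mathcal X(\lambda_1+0,\kappa)$ on the initial ray. The thresholds (4.1) all lie in $(-1,1)$, and they are positive for $a<\kappa_i$. Hence $\mathcal S$ is a union of cells for the pair $(\mu_0,x)$ with zero weights. Modulo $\pi$, its relations have the form
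$$x^{\kappa_i}\Big(\varepsilon_i+\sum_{\kappa_j>\kappa_i}u_{ij}(x)\varepsilon_j\Big).$$
After a triangular change of generators, each of these cells has module $M(\kappa)$.

A $\mu_0$-bounded norm with that module is the same thing as an $x$-stable lattice $L$ of Jordan type $\kappa$. The norm is standard exactly when $L$ is, and then $D$ is the colength of $L$. Since $0<w_j<1/n$, the weights $w$ and $0$ define the same standard frames. Proposition 3.1 gives
$$I_V(\mathcal S)=a_\kappa(q)\sum_{L\text{ standard of type }\kappa}t^{\operatorname{length}\Omega/L}.\tag{5.1}$$
Here $a_\kappa(q)=|\operatorname{Aut}\bigoplus\mathbb F_q[x]/x^{\kappa_i}|$ is a monic integer polynomial in $q$.

**Step 2: a finite tree.** At time $\lambda_1$, all the roots lie above $\mu_{\lambda_1}$ with direction $T$, because $v(\theta_\alpha)\ge1/n$.

Suppose a set $S$ of indices is travelling along a ray. If $S=\{\alpha\}$ and $m=n_\alpha$, stop: this is a *leaf*. Otherwise continue to the finite rational time $\min_{\alpha\in S}v(\phi(\theta_\alpha))$. There, divide $S$ by direction and send each part along the ray of its direction.

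At such an event, either $S$ splits, or $m$ increases, or all the directions equal one linear prime $T-\xi$ with $\xi\neq0$. Call the last case a *recentering*. It preserves $(e,f)$ and $\lambda$, and it occurs only at integer $s$.

Away from a leaf, $\lambda$ is bounded. If $m<n_\alpha$ for some $\alpha\in S$, then $\lambda\le\beta_m(\theta_\alpha)$. This is finite because $\theta_\alpha^m$ lies outside the closed span of the lower powers. Otherwise $S$ contains two indices $\alpha\neq\alpha'$, and $\lambda=\mu(P_\alpha)\le v(P_\alpha(\theta_{\alpha'}))$. So the tree is finite.

**Step 3: the type determines the tree, up to recenterings.** Follow one index $\alpha$. Suppose the degree jumps at heights $h_0<h_1<\cdots$, on rays with polynomials $\phi_0,\phi_1,\dots$ of degrees $1=m_0<m_1<\cdots$. The final degree is $n_\alpha$.

By Lemma 2.1, the products $\prod\phi_i(\theta_\alpha)^{a_i}$ with $0\le a_i<m_{i+1}/m_i$ form an orthogonal basis of $E_\alpha$. This basis contains one monic polynomial of each degree below $n_\alpha$. Therefore
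$$\beta_{\sum a_im_i}(\theta_\alpha)=\sum a_im_ih_i .$$
In particular $h_i=\beta_{m_i}/m_i$. Also $m_{i+1}$ is the least $m$ with $\beta_m>mh_i$, or $n_\alpha$ if there is none.

After the jump at $h_i$, the group $\frac1e\mathbb Z$ is generated by $1,m_0h_0,\dots,m_ih_i$, and $f=m_{i+1}/e$. Thus $\tau$ determines the invariants along each path as functions of the height. By (3.3), it also determines the heights at which the paths separate.

Finally, $\tau$ determines the exponents of $q$ and $t$ in each monomial $\Xi(k)$. The exponent of $q$ depends only on $e,f,\lambda,w,k$, and
$$\delta=\sum_j\sum_{a<k_j}\big(m(a\lambda+w_j)+\beta_0+\dots+\beta_{m-1}\big).$$

**Step 4: the recursion.** On a ray carrying $S$, write $I(\lambda\pm0,k)=I_{V_S}(\mathcal X(\lambda\pm0,k))$, where $V_S=\bigoplus_{\alpha\in S}E_\alpha^{c_\alpha}$. This is constant between critical times. By Proposition 3.1 it does not change in case (b) of Lemma 4.1. In case (a),
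$$I(\lambda-0,k)=Q^{-1}I(\lambda+0,k)+(1-Q^{-1})\frac{\Xi(k)}{\Xi(k')}\,I(\lambda+0,k').$$
If $s$ has denominator $b$, then Propositions 3.1 and 3.2 and (4.2) give
$$I(\lambda-0,k)=Q^{-\sum\lfloor k_i/b\rfloor}\,\Xi(k)\sum_{(l_\psi)}\prod_\psi\frac{I_\psi(\lambda_\psi+0,l_\psi)}{\Xi((\deg\psi)l_\psi)} .$$
Here $\psi$ runs over the directions of $S$, and $I_\psi$ refers to the ray of $\psi$. The sum is over the decompositions $k=\sum(\deg\psi)l_\psi$ with $m(\deg\psi)|l_\psi|=\dim V_\psi$. A recentering gives the same numerical rule as passing the same time with direction $T$.

Just after reaching a leaf, $\mu$ agrees with $v$ on $F[x]_{<m}=E_\alpha$. So the $\mu$-bounded norms are exactly the $E_\alpha$-norms, and $T=\operatorname{in}(P_\alpha)$ kills their graded modules. Hence $Z(M(k))=0$ unless all $k_i\le1$.

If all $k_i\le 1$, the $c_\alpha$ remaining weights are distinct modulo $\frac1e\mathbb Z$. The standard norms then correspond to the complete flags in $\mathbb F_Q^{c_\alpha}$, and $|\operatorname{Aut}M(k)|=(Q-1)^{c_\alpha}$. Therefore
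$$Z(M(k))=t^D\prod_{i=1}^{c_\alpha}(Q^i-1),\qquad D=-f\sum_{i:\,k_i=1}\ \sum_{\gamma\in(w_i+\frac1e\mathbb Z)\cap[0,1)}\gamma .$$

Only finitely many critical times occur in the tree. So each coefficient of $I_V(\mathcal S)$ is the value at $q$ of an integer Laurent polynomial determined by $\tau$ and $\kappa$.

**Step 5: polynomiality.** By (5.1), the count in Theorem 1 is given by a rational function determined by $\tau,j,\kappa$. It has an integer numerator and a monic integer denominator.

Let $F'/F$ be unramified of degree prime to $n!$. The $P_\alpha$ stay irreducible over $F'$. An integral basis of $F'$ containing $1$ is orthonormal over each $E_\alpha$, so the $\beta_m$ are unchanged. Thus $\tau$ occurs for infinitely many $q$, and the rational function takes integer values at all of them.

Divide the numerator by the denominator in $\mathbb Z[q]$. The remaining fraction tends to $0$ and is integral at infinitely many $q$, so it vanishes. This proves Theorem 1. ∎

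**Proof of Corollary 2.** Choose coordinates $x,y$ such that $y=0$ is not a branch, and take $O=\mathbb F_q[[y]]$. Weierstrass preparation puts us in the setting of Theorem 1. Since $\operatorname{rk}L$ is the number of parts of $\kappa$, $\mathcal H^{mot}$ is given by a polynomial depending only on $\tau$.

Here $n_\alpha$ is the order of $y$ on the branch $\alpha$, and $v(\operatorname{Res}(P_\alpha,P_{\alpha'}))$ is an intersection number.

A monic polynomial attaining $\beta_m$ lies in $O[x]$. Otherwise we could increase its value by replacing a factor with non-integral roots by a power of $x$. So the orthogonal basis of Step 3 is an $O$-basis of $O[\theta_\alpha]$. Since $E_\alpha/F$ has residue degree $1$, the $\beta_m$ are distinct modulo $\mathbb Z$. They are increasing, because $\beta_{m+1}\ge\beta_m+v(\theta_\alpha)$. Thus the numbers $n_\alpha\beta_m$ list, in increasing order, the least elements of the branch semigroup in each class modulo $n_\alpha$.

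Hence $\tau$ is determined by the data in the corollary together with the $n_\alpha$. If $y=0$ is transverse to all the branches, then $n_\alpha$ is the least positive element of the semigroup, and we are done.

In general, extend the constants to $\mathbb F_{q^i}$, which does not change $\tau$. A transverse coordinate exists for all large $i$. The polynomials attached to the two coordinates then agree at infinitely many values $q^i$, so they are equal. ∎

## 6. Proof of Theorem 3

### 6.1. The Kac–Rice formula

For a separable monic $P$ of degree $N$, put $E=F[x]/P$ and $J(P)=\operatorname{vol}(O[x]_{<N})/\operatorname{vol}(O_E^\times)$, with both volumes taken in $E$.

**Lemma 6.1.** Let $X$ be uniform in a cell with module $M$. Then $\det X$ is almost surely separable, and its density at $P$ is proportional to $J(P)\,Z_{F[x]/P}(M)|_{t=1}$.

*Proof.* The discriminant of $\det X$ is a nonzero polynomial on $\mathcal X$, as diagonal matrices show. This gives separability.

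Let $C_X$ be multiplication by $x$ on $W\cong\mathcal P/(\rho_i)_i$. The map
$$(h,X)\mapsto(A,y)=\big(hC_Xh^{-1},(h\varepsilon_j)_j\big)$$
is an isomorphism of varieties from $\mathrm{GL}(W)\times\mathcal X$ onto the open set where $y$ is a frame for $A$. Its Jacobian is a unit, hence a constant times a power of $\det h$. Scaling $h$ determines the power:
$$dA\,dy\propto|\det h|^r\,d^\times h\,dX .$$
In the same way, $dA\,du\propto|\det g|\,d^\times g\,dP$ for a single cyclic vector $u$.

Parametrize the triples $(A,y,u)$ in both ways, writing $u=hu'$ and $y=gy'$. Then $h=g\,h_{y'}$. Taking determinants in monomial bases, we obtain
$$dX\,du'\propto|\det h_{y'}|^{-r-1}\,dP\,dy'.$$
Here $P=\det X$, and $y'$ is the image of $(\varepsilon_j)$ under the isomorphism $W\to E$ that sends $u'$ to $1$.

For fixed $X$, the vectors $u'$ that make $y'$ standard form one $O_E^\times$-orbit. This orbit has volume $J(P)^{-1}|\det h_{y'}|^{-1}$. So $\det X$ has density proportional to
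$$J(P)\int_{y'\text{ standard},\ X(y')\in\mathcal C}|\det h_{y'}|^{-r}\,dy'.$$
The measure in this integral does not depend on the basis of $E$ used to normalize it. Proposition 3.1 finishes the proof. ∎

So the law of $\det X$ depends only on $M$.

For a diagonal cell, this law is that of a product of *independent* polynomials $P_\psi$, one for each primary component $M_\psi$. Indeed, $Z$ factors by Proposition 3.2, and the factorization $P=\prod P_\psi$ by direction is unique. Both the Jacobian of multiplication and the ratio $J(P)/\prod J(P_\psi)$ are products of absolute values of resultants, and these are constant by (3.3).

### 6.2. A universal system

Now let $q$ be an indeterminate, and write $q_F$ for the size of the residue field. In $\mathbb Q(q)[\zeta_{e,f}:e,f\ge1][[u_1,\dots,u_n]]$, define commuting ring endomorphisms
$$\Psi_d:\ q\mapsto q^d,\ \ u_i\mapsto u_i^d,\ \ \zeta_{e,f}\mapsto\zeta_{e,df};\qquad\qquad\Gamma_b:\ \zeta_{e,f}\mapsto\zeta_{be,f}.$$

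A series $S$ with constant term $1$ can be written uniquely as $\exp\sum_d\Psi_d(g)/d$, where $g$ has no constant term. For $a\in\mathbb Q(q)$, put $S^{[a]}=\exp\sum_d\Psi_d(ag)/d$. Then
$$S^{[q-1]}=\prod_d(\Psi_dS)^{\pi_d},$$
where the polynomials $\pi_d(q)$ are defined by $\sum_{d\mid j}d\pi_d=q^j-1$. Thus $\pi_d$ counts the monic irreducible polynomials of degree $d$ with nonzero constant term, and $d\pi_d\in(q-1)\mathbb Z[q]$.

For all generic $\omega$, we seek $1$-periodic step functions $s\mapsto U_k(s,\omega)\in\mathbb Q(q)[\zeta]$. Write $U^-$ for left limits and $U^+$ for right limits. The conditions are as follows.

**(U0)** $U_0=1$, and $U_k=\zeta_{1,1}$ if $|k|=1$.

**(U1)** For irrational $s$, $U_k^-=q^{-1}U_k^++(1-q^{-1})U_{k'}^+$ in case (a) of Lemma 4.1, and $U_k^-=U_k^+$ otherwise.

**(U2)** If $s$ has denominator $b$, put $S^\pm(u)=\sum_l\Gamma_bU_l^\pm(0,b\omega)u^l$. Then
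$$\sum_kq^{\sum\lfloor k_i/b\rfloor}U_k^-(s,\omega)u^k=\Big(\sum_kU_k^+(s,\omega)u^k\Big)\,S^+(u^b)^{[q-1]}.$$

Let $\mathcal I$ be the $\Lambda$-span of the elements $\zeta^\sigma/\gamma_\sigma$, where $\zeta^\sigma=\prod\zeta_{e,f}^{m_{e,f}}$.

**Lemma 6.2.** This system has a unique solution, and the solution takes values in $\mathcal I$.

*Proof.* The conditions are consistent for $|k|\le1$. For $|k|\ge2$, use induction on $|k|$, and for fixed $|k|$ use descending induction on $\sum k_i^2$. The move $k\to k'$ increases $\sum k_i^2$. Each condition then reads
$$U_k^-=p\,U_k^++\text{known terms}.$$
Here $p=q^{-1}$ in case (a), $p=q^{-\sum\lfloor k_i/b\rfloor}$ for $b>1$, and $p=q^{1-|k|}$ for $b=1$. Only finitely many conditions in each period differ from $U_k^-=U_k^+$.

A slot with $a<\min(k_i,k_j)$ is critical $k_i-a$ times per period. So the product of the factors $p$ over one period is $q^{1-H(k)}$, where
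$$H(k)=\sum_{i,j}\ \sum_{a<\min(k_i,k_j)}(k_i-a)=\tfrac12\Big(|k|^2+\sum_{i,j}\min(k_i,k_j)\Big)\ge3.$$
Going once around a period therefore determines $U_k$ uniquely, after a division by $1-q^{1-H(k)}$.

The ring $\mathcal I$ is the divided power algebra over $\Lambda$ on the elements $\zeta_{e,f}/f$. Let $\mathcal I_+$ be its augmentation ideal. It is stable under $\Gamma_b$, and $\Psi_d\mathcal I_+\subset d\,\mathcal I_+$. We have
$$(1+\Psi_dg)^{\pi_d}=\sum_j\ \prod_{i<j}(d\pi_d-di)\cdot\frac{(\Psi_dg/d)^j}{j!}.$$
By induction, all the known terms therefore lie in $(q-1)\mathcal I_+$. Since $(q-1)/(1-q^{1-H(k)})\in\Lambda$, we get $U_k\in\mathcal I_+$. ∎

### 6.3. The system computes the probabilities

**Lemma 6.3.** On any ray over $F$ with invariants $(e,f)$, let $X$ be uniform in $\mathcal X(\lambda\pm0,k)$. Then
$$\mathbb E\big[\zeta^{\sigma(\det X)}\big]=\big(\Psi_f\Gamma_eU_k^\pm(e\lambda,ew)\big)\big|_{q=q_F}.$$

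*Proof.* Suppose $|k|=1$, and work at a nearby noncritical time. A root $\theta$ of $\det X$ lies above $\mu$, so $K$ embeds in $\operatorname{gr}F(\theta)$. Comparing dimensions shows that $\det X$ is irreducible with invariants $(e,f)$, as required.

For $|k|\ge2$, use the same induction as in Lemma 6.2. By Lemma 4.1, §6.1 and (4.2), the expectations obey the rules (U1) and (U2). In case (c) there are $\pi_d(Q)$ primes $\psi\ne T$ of degree $bd$. Their rays have invariants $(eb,fd)$ and are born at integer $s$. Summing over the factorizations of the $g_i$ gives the product in (U2).

Subtract the two sides of the claimed formula. The terms covered by the induction hypothesis cancel. At a non-integer $s$, the error before the crossing is $p(Q)$ times the error after it. At an integer $s$, it is $Q^{1-|k|}$ times the average of the errors on $Q$ rays with the same invariants.

Let $B$ be the supremum of the absolute values of the coefficients of the error, over all rays with invariants $(e,f)$ and all times. It is finite, because probabilities are bounded and $U_k(\cdot,ew)$ takes finitely many values. One period gives $B\le Q^{1-H(k)}B$, so $B=0$. ∎

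Take the initial ray, $k=(1,\dots,1)$, $\lambda=-\frac12$, and a generic $w$ with all $|w_i-w_j|<\frac12$. Then $\mathcal X^\pm=xI+M_n(O)$. So the probability of type $\sigma$ is the coefficient of $\zeta^\sigma$ in $U_k(-\frac12,w)$. By Lemma 6.2, it has the form $R_\sigma/\gamma_\sigma$ with $R_\sigma\in\Lambda$.

### 6.4. The functional equation

Let a bar denote the substitution $q\mapsto1/q$. We claim that
$$\overline{U_k(-s,-\omega)}=U_k(s,\omega)\tag{6.1}$$
away from the jumps. By uniqueness, it suffices to show that the left side solves the system. Negating $(s,\omega)$ preserves the cases of Lemma 4.1 and exchanges left and right limits. So we must check that each rule remains true when $q$ is inverted and $+$ and $-$ are exchanged.

*Rule (U1).* In case (a), we have $k_i'-c=k_j>k_j'$. So $k'$ falls under case (b) at the same time, and $U_{k'}^+=U_{k'}^-$. Solving (U1) gives
$$U_k^+=qU_k^-+(1-q)U_{k'}^-,$$
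as required. Case (b) is immediate.

*Rule (U2).* Apply $\Gamma_b$ to (U2) at $(0,b\omega)$. This gives $S^-(qu)=S^+(u)^{[q]}$. The substitution $u\mapsto qu$ commutes with every $\Psi_d$, so
$$S^+(u/q)^{[q-1]}=S^-(u)^{[1-1/q]}.$$
Now apply the linear map $u^k\mapsto q^{-\sum\lfloor k_i/b\rfloor}u^k$ to (U2) at $(s,\omega)$. It turns the factor $S^+(u^b)^{[q-1]}$ into $S^+(u^b/q)^{[q-1]}$. Rearranging gives
$$\sum_kq^{-\sum\lfloor k_i/b\rfloor}U_k^+u^k=\Big(\sum_kU_k^-u^k\Big)S^-(u^b)^{[1/q-1]}.$$
This proves (6.1).

For $k=(1,\dots,1)$, (6.1) and periodicity give $\overline{U_k(-\frac12,w)}=U_k(-\frac12,-w)$. The right side equals $U_k(-\frac12,w)$, since both compute the matrix probabilities at every prime power. Hence $R_\sigma(1/q)=R_\sigma(q)$.

Finally, if the factor degrees of $\sigma$ form the partition $\mathbf d$, then $\gamma_\sigma$ divides $z_{\mathbf d}$. So $z_{\mathbf d}$ times the probability of $\mathbf d$ is a bar-invariant element of $\Lambda$. Write it as $N/D$, with $N\in\mathbb Z[q^{\pm1}]$ and $D$ a product of polynomials $\Phi_m$, $m\ge2$. Then $D$ is monic and palindromic.

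Each squarefree polynomial over $\mathbb F_q$ with factor degrees $\mathbf d$ is the characteristic polynomial of $|\mathrm{GL}_n(\mathbb F_q)|/\prod(q^{d_i}-1)$ matrices. There are $(1/z_{\mathbf d}+o(1))q^n$ such polynomials, and $\sum_{\mathbf d}1/z_{\mathbf d}=1$. By Hensel's lemma, $N/D\to1$ as $q\to\infty$. So $N$ is monic of the same degree as $D$. Bar-invariance gives $q^{\deg D}N(1/q)=N(q)$, so $N$ is a palindromic polynomial. This proves Theorem 3. ∎

## References

- [BCFG] M. Bhargava, J. Cremona, T. Fisher, S. Gajović, *The density of polynomials of degree n over $\mathbb Z_p$ having exactly r roots in $\mathbb Q_p$*, arXiv:2101.09590.
- [Ca] X. Caruso, *Where are the zeroes of a random p-adic polynomial?*, Forum Math. Sigma 10 (2022).
- [Ch] I. Cherednik, *Superpolynomials of algebraic links*, arXiv:2410.14703.
- [CP] I. Cherednik, I. Philipp, *DAHA and plane curve singularities*, Algebr. Geom. Topol. 18 (2018).
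- [GWY] Asvin G, Y. Wei, J. Yin, *A Chebotarev density theorem over local fields*, arXiv:2212.00294.
- [HJO] Y. Huang, R. Jiang, A. Oblomkov, *Quot scheme of points on torus knot singularities*, arXiv:2608.16086.
- [KTr] O. Kivinen, M.-T. Trinh, *The Hilb-vs-Quot conjecture*, arXiv:2310.19633.
- [KTs] O. Kivinen, C.-C. Tsai, *Shalika germs for tamely ramified elements in $GL_n$*, arXiv:2209.02509.
- [LS] E. Lapid, M. Shusterman, *Supercuspidal, discrete, and elliptic densities for reductive groups over non-archimedean local fields*, arXiv:2611.09555.
- [Ma] S. MacLane, *A construction for absolute values in polynomial rings*, Trans. Amer. Math. Soc. 40 (1936).
- [Pi] J. Piontkowski, *Topology of the compactified Jacobians of singular curves*, Math. Z. 255 (2007).
- [SV] J. Shen, R. Van Peski, *Eigenvalues of p-adic random matrices*, arXiv:2601.06283.
- [We] A. Weil, *Basic Number Theory*, Springer.
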